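\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\DD{\mathbb D}
\def\HH{\mathbb H}
\def\U{\mathcal U}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\Q{{\bf Q}}
\def\PP{{\bf P}}
\def\RP{{\bf RP}}
\def\Ind{{\rm Ind}}
\def\Hom{{\rm Hom}}
\def\ep{\epsilon}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Nilsystems, flags and multiple correlations]{Nilsystems, independence along flags and multiple correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

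\begin{abstract}
We prove that every multiple correlation sequence with polynomial iterates, for transformations that commute or generate a nilpotent group, is the sum of a nilsequence and a null sequence. No ergodicity is assumed, and any number of variables is allowed. The proof rests on a new notion, independence along flags. In a minimal system the pairs with this property are exactly the regionally proximal pairs of infinite order, so their absence characterizes $\infty$-step nilsystems with no distality hypothesis. We also define a complexity of order $d$ for open covers, and show that a transitive system is an inverse limit of $d$-step nilsystems if and only if this complexity is bounded for every cover.
\end{abstract}

\maketitle

\section{Introduction}

This paper characterizes inverse limits of nilsystems by independence and by complexity, and uses the same mechanism to decompose multiple correlation sequences. We begin with the three problems behind the work and then state the theorems.

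\subsection{Motivations}

The first problem is to recognize nilsystems by independence. Dong, Donoso, Maass, Shao and Ye \cite{DDMSY} introduced $\infty$-step nilsystems, the minimal systems whose relation $\RP^{[\infty]}$ is trivial, and identified them with the inverse limits of minimal nilsystems. They proved that a minimal system with no nontrivial pair that is independent along arbitrarily long finite IP-sets is an almost one-to-one extension of such a system. Qiu and Yu \cite{QY} showed that this extension is regular, which settled the unique ergodicity conjecture of \cite{DDMSY}. The extension cannot be removed, because IP-independence does not distinguish a Sturmian system from its underlying rotation. One would like a form of independence that detects every pair of $\RP^{[\infty]}$.

The second problem is to recognize nilsystems by complexity. Blanchard, Host and Maass \cite{BHM} proved that equicontinuity is equivalent to bounded complexity of all open covers. Nilsystems have polynomial complexity \cite{DDMSY}, with a degree computed by Host, Kra and Maass \cite{HKM14}. The converse fails for substitutions, and Qiao \cite{Qiao} showed that linear complexity does not characterize systems of order two even among distal systems. So a higher order version of \cite{BHM} requires a different complexity function.

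The third problem comes from ergodic theory. By the theorems of Herglotz and Wiener, $\int f_0\cdot f_1\circ T^n\,d\mu$ is an almost periodic sequence plus a \emph{null} sequence, one that tends to zero in uniform density. Bergelson, Host and Kra \cite{BHK} proved that, for ergodic $T$, the sequence $\int \prod_{i=0}^{\ell} f_i\circ T^{in}\,d\mu$ is a nilsequence plus a null sequence. Leibman \cite{L10,L15} extended this to polynomial iterates of a single, not necessarily ergodic, transformation.

Frantzikinakis asked whether such a decomposition holds for commuting transformations; see \cite[Problem 20]{F16}. He proved an approximate version, with an error that is small in mean but need not be null \cite{F15}; see \cite{FH} for several variables. Exact decompositions were obtained under ergodicity assumptions in \cite{FM,DFKS}, and for pairwise independent polynomials by Frantzikinakis and Kuca \cite{FK}. Leng \cite{Leng} treated linear iterates of arbitrary commuting transformations, with a generalized nilsequence as the structured term. To our knowledge the problem was open for general polynomial iterates of commuting transformations, and for nilpotent groups, whose structure theory is much less developed (see \cite{KKS}).

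The first and third problems share an obstruction. Approximation in mean produces a \emph{measurable} function on an inverse limit of nilsystems, and an exact decomposition needs a \emph{continuous} one. Discontinuities are also the source of almost one-to-one extensions. We remove both obstructions by the same argument.

\subsection{Main results of the paper}

Throughout, a $d$-step nilsequence is a uniform limit of sequences $f(T^nx)$, where $f$ is a continuous function on a $d$-step nilsystem.

\begin{mthm}\label{A}
Let $T_1,\ldots,T_q$ be invertible measure preserving transformations of a probability space $(\Omega,\mu)$ that generate a nilpotent group. Let $p_{ij}:\Z^r\to\Z$ be polynomials and $f_0,\ldots,f_\ell\in L^\infty(\mu)$. Then
\begin{equation}\label{corr}
a(n)=\int f_0\cdot\prod_{i=1}^{\ell} f_i\circ\big(T_1^{p_{i1}(n)}\cdots T_q^{p_{iq}(n)}\big)\,d\mu ,\qquad n\in\Z^r,
\end{equation}
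is, in a unique way, the sum of a $d$-step nilsequence and a null sequence. The integer $d$ depends only on $\ell$, the nilpotency class and the maximal degree of the polynomials. For $a(n)=\int f_0\cdot\prod_{i=1}^\ell f_i\circ T_i^n\,d\mu$ with commuting $T_i$, one can take $d=\ell$.
\end{mthm}

In Section \ref{s-comp} we attach to an open cover $\U$ a complexity $c_d(\U,n)$ of order $d$. For $d=1$ it is bounded exactly when the usual complexity is, so the next theorem extends \cite{BHM}, for transitive systems, to all orders.

\begin{mthm}\label{B}
A transitive system is an inverse limit of minimal $d$-step nilsystems if and only if $\sup_n c_d(\U,n)<\infty$ for every finite open cover $\U$.
\end{mthm}

The proof also gives an analogue for nilsequences of Bochner's criterion for almost periodicity (Theorem \ref{bochner}).

Let $\HH=\bigoplus_{j\ge1}\Z e_j$. A \emph{limit progression} in $(X,T)$ is a pointwise limit of maps $t\mapsto T^{\theta(t)}x$ on $\HH$, where $x\in X$ and $\theta\in\Hom(\HH,\Z)$. A pair $(x_0,x_1)$ is \emph{independent along flags} if, for each $s\in\{0,1\}^{\N}$, some limit progression equals $x_{s(j)}$ on $e_j+\Z e_1+\cdots+\Z e_{j-1}$ for every $j$. We denote the set of these pairs by $\Ind_{fl}(X,T)$.

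\begin{mthm}\label{C}
Let $(X,T)$ be minimal. Then $\Ind_{fl}(X,T)=\RP^{[\infty]}(X,T)$, and the following are equivalent.
\begin{enumerate}
\item $(X,T)$ is an $\infty$-step nilsystem.
\item Every finite open cover has bounded complexity of some order.
\item For all $f\in C(X)$ and $x\in X$, the sequence $f(T^nx)$ is a uniform limit of sequences of the form \eqref{corr}.
\item For every limit progression $c$ and every $f\in C(X)$, the averages of $f\circ c$ converge along every F{\o}lner sequence of $\HH$.
\item $\Ind_{fl}(X,T)$ is the diagonal.
\end{enumerate}
\end{mthm}

Here is the idea. The cosets $e_j+\Z e_1+\cdots+\Z e_{j-1}$ contain a F{\o}lner sequence of $\HH$, so a nontrivial independent pair produces divergent averages. Correlation sequences cannot produce them, by Walsh's convergence theorem \cite{Wa} in the form proved by Zorin-Kranich \cite{ZK16} for amenable groups. On the other hand, independent pairs are easy to construct, because factor maps of minimal distal systems are open. Thus a convergence theorem for a group of infinite rank forces continuity for a single sequence.

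The scheme is modelled on the classical theory of weakly almost periodic functions, with flags in the role of Grothendieck's double limit criterion. The use of many separated scales to exclude a jump was suggested by Tao's work on the multilinear Hilbert transform \cite{Tao}.

\subsection{Organization of the paper}

Section \ref{s-pre} collects the results that we quote. Section \ref{s-flag} constructs independent pairs, and Section \ref{s-corr} proves Theorem \ref{A}. Complexity of higher order is the subject of Section \ref{s-comp}, where Theorems \ref{B} and \ref{C} are proved. Section \ref{s-app} contains applications to recurrence and to primes, and some questions.

\section{Preliminaries}\label{s-pre}

\subsection{Topological dynamical systems}

A \emph{$\Z^r$-system} $(X,T)$ is an action $(T^n)_{n\in\Z^r}$ by homeomorphisms of a compact metric space. When $r=1$ we say \emph{system}. A point is \emph{minimal} if its orbit closure is minimal; its visits to any nonempty open subset of that closure then form a syndetic set. A bounded sequence is called minimal if it is a minimal point for the shift.

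For an ultrafilter $u$ on $\Z^r$ we write $ux=u\text{-}\!\lim_n T^nx$. For a bounded sequence $a$ this means $(ua)(n)=u\text{-}\!\lim_k a(n+k)$. We use the following standard facts; see \cite{Au}, and \cite{Gl} for relatively invariant measures.

\begin{itemize}
\item[(D1)] A factor map $\pi$ between minimal systems is semi-open. Consequently, if $U$ is a neighborhood of $x$, then $\pi(x)$ lies in the closure of ${\rm int}\,\pi(U)$.
\item[(D2)] In a distal system every point is minimal. A factor map $\pi:X\to Y$ between minimal distal systems is open. It also has a relatively invariant measure, that is, a continuous equivariant family of probability measures $\lambda_y$ supported on the fibres $\pi^{-1}(y)$.
\item[(D3)] If $u$ is a minimal idempotent of $\beta\Z^r$, then $ux$ is minimal and $u(ux)=ux$. Every minimal point is fixed by some minimal idempotent. Idempotents fix all points of a distal system. Hence $(z,x)$ is minimal whenever $x$ is minimal and $z$ belongs to a distal system.
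\end{itemize}

We write $\E_{|n|\le N}$ for the average over the integer cube $[-N,N]^r$. A bounded sequence $e$ is \emph{null} if $\sup_k\E_{|n|\le N}|e(k+n)|\to0$ as $N\to\infty$.

\subsection{Nilsystems and nilsequences}

A \emph{$d$-step nilsystem} is an action of $\Z^r$ by left translations on $L/\Gamma$, where $L$ is a $d$-step nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup. It is distal, and its orbit closures are minimal, uniquely ergodic $d$-step nilsystems \cite{L05}. A \emph{system of order $d$} is an inverse limit of minimal $d$-step nilsystems.

By taking orbit closures in countable products, one sees that any countable family of $d$-step nilsequences has the form $f_i(T^nz)$, for one system $Z$ of order $d$, one point $z\in Z$, and functions $f_i\in C(Z)$. Conversely, all such sequences are $d$-step nilsequences. In particular nilsequences are minimal.

For $r=1$, let $\Q^{[d]}$ be the closure of the set of points $(T^{{\bf n}\cdot\ep}x)_{\ep\in\{0,1\}^d}$ with $x\in X$ and ${\bf n}\in\Z^d$. In a minimal system, $\RP^{[d]}$ is the set of pairs $(x,y)$ with $(x,y,\ldots,y)\in\Q^{[d+1]}$, and $\RP^{[\infty]}=\bigcap_d\RP^{[d]}$.

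\begin{thm}[\cite{HKM10,SY,DDMSY}]\label{top}
Let $(X,T)$ be a minimal system.
\begin{enumerate}
\item $X$ has order $d$ if and only if each point of $\Q^{[d+1]}$ is determined by any $2^{d+1}-1$ of its coordinates. Factors of systems of order $d$ have order $d$.
\item $\RP^{[d]}$ is a closed invariant equivalence relation, and $X_d=X/\RP^{[d]}$ is the maximal factor of order $d$.
\item $X_\infty=X/\RP^{[\infty]}$ is the inverse limit of the $X_d$ and is an $\infty$-step nilsystem. In particular it is distal.
\end{enumerate}
\end{thm}

The next theorem is due to Glasner, Huang, Shao, Weiss and Ye \cite{GHSWY}. We use the formulation of \cite[Theorem 1.1]{GKLMRR}, for linear polynomials. It is needed only for Theorem \ref{C}.

\begin{thm}\label{tcf}
Let $(X,T)$ be a minimal system and $\pi:X\to X_\infty$ the factor map. Let $a_1,\ldots,a_k$ be distinct integers and $U_1,\ldots,U_k\subset X$ nonempty open sets. If $\bigcap_i T^{-a_in}\,{\rm int}\,\pi(U_i)\ne\emptyset$ for some $n\in\Z$, then $\bigcap_iT^{-a_iq}U_i\neq\emptyset$ for some $q\in\Z$.
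\end{thm}

For an ergodic measure preserving action of $\Z^r$, the Host--Kra seminorms are given by
$$\hk{f}_1=\Big|\int f\,d\mu\Big|,\qquad \hk{f}_{j+1}^{2^{j+1}}=\lim_{H\to\infty}\E_{|h|\le H}\hk{f\circ T^h\cdot\bar f}_j^{2^j}.$$

\begin{thm}[\cite{HK} for $r=1$; \cite{Gr,CS}]\label{hk}
Let $\Z^r$ act ergodically on a standard probability space, and let $d\ge1$. There is a factor $Z_d$, isomorphic to a $\Z^r$-system of order $d$ with its invariant measure, such that a bounded function $f$ satisfies $\E(f|Z_d)=0$ if and only if $\hk{f}_{d+1}=0$.
\end{thm}

\subsection{Polynomial maps and correlations}

A \emph{filtration of length $k$} on a group $G$ is a chain of subgroups $G=G_0\supset G_1\supset\cdots$ with $G_{k+1}=\{1\}$ and $[G_i,G_j]\subset G_{i+j}$. Let $A$ be a countable abelian group. For $g:A\to G$ put $D_hg(n)=g(n+h)g(n)^{-1}$. Let $P_l$ be the set of maps $g$ such that $D_{h_1}\cdots D_{h_i}g$ takes its values in $G_{i+l}$ for all $i\ge0$ and $h_1,\ldots,h_i\in A$. The elements of $P_0$ are the \emph{polynomial maps}.

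By the Lazard--Leibman theorem \cite{L02,ZK16}, each $P_l$ is a group under pointwise multiplication. Clearly $P_{l+1}\subset P_l$, $D_hP_l\subset P_{l+1}$ and $P_{k+1}=\{1\}$.

\begin{de}
Let $\cC_{\ell,k}(A)$ be the set of functions
$$a(n)=\int\prod_{i=0}^{\ell}f_i\circ g_i(n)\,d\mu,\qquad n\in A,$$
where a countable group $G$ with a filtration of length $k$ acts on a probability space $(\Omega,\mu)$ preserving $\mu$, the maps $g_i:A\to G$ are polynomial, and $|f_i|\le1$. Let $\cL_\ell(A)\subset\cC_{\ell,1}(A)$ be the subset obtained when $G=G_1$ is abelian, $g_0=1$ and all the $g_i$ are homomorphisms. A \emph{correlation} is a scalar multiple of an element of some $\cC_{\ell,k}(A)$.
\end{de}

The sequence \eqref{corr} is a correlation. Indeed, let $G=\langle T_1,\ldots,T_q\rangle$ have class $c$ and lower central series $\gamma_1=G\supset\gamma_2\supset\cdots$, and let $D\ge1$ bound the degrees. Then $G_i=\gamma_{\lceil i/D\rceil}$, $i\geq 1$, defines a filtration of length $cD$. Each map $n\mapsto T_j^{p_{ij}(n)}$ is polynomial for it, and so are products of such maps.

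We need only the following consequence of the norm convergence theorem of Walsh \cite{Wa} and Zorin-Kranich \cite{ZK16}. The latter paper allows any countable amenable group $A$, and it matters here that $A$ need not be finitely generated.

\begin{thm}[{\cite[Theorem 1.1]{ZK16}}]\label{walsh}
If $a$ is a correlation on a countable abelian group $A$ and $(\Phi_j)$ is a F{\o}lner sequence in $A$, then $|\Phi_j|^{-1}\sum_{n\in\Phi_j}a(n)$ converges.
\end{thm}

\section{Independence along flags}\label{s-flag}

\subsection{Limit progressions}

Identify $\Z^m$ with $\Z e_1+\cdots+\Z e_m\subset\HH$, and put
$$F_j=e_j+\Z^{j-1},\qquad j\geq 1.$$
These sets are pairwise disjoint. For a $\Z^r$-system $(X,T)$, let $\PP(X)$ be the closure in the compact metrizable space $X^{\HH}$ of the maps $t\mapsto T^{\theta(t)}x$, where $x\in X$ and $\theta\in\Hom(\HH,\Z^r)$. Define $\PP_m(X)\subset X^{\Z^m}$ in the same way, with $\Z^m$ in place of $\HH$.

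\begin{de}
A pair $(x_0,x_1)$ is an \emph{$\Ind_{fl}$-pair} if for every $s\in\{0,1\}^\N$ there is $c\in\PP(X)$ such that $c(t)=x_{s(j)}$ for all $j\ge1$ and $t\in F_j$.
\end{de}

The set $\Ind_{fl}(X,T)$ of these pairs is invariant, and factor maps send $\Ind_{fl}$-pairs to $\Ind_{fl}$-pairs.

For $m,N\ge1$ let
$$S=S_{m,N}=[-N,N]^m\cap(F_1\cup\cdots\cup F_m),$$
and for $t\in S$ let $j(t)$ be the index with $t\in F_{j(t)}$. By compactness, $(x_0,x_1)$ is an $\Ind_{fl}$-pair as soon as the following holds. For all $s,m,N$ and all open neighborhoods $U_j$ of $x_{s(j)}$, $1\le j\le m$, there are $x\in X$ and $\theta\in\Hom(\Z^m,\Z^r)$ with
\begin{equation}\label{finite}
T^{\theta(t)}x\in U_{j(t)}\qquad\text{for all }t\in S.
\end{equation}

\begin{ex}
In the Sturmian extension of the rotation by $\alpha$, let $x_+$ and $x_-$ be the two points over $0$, approached from the right and from the left. Choose $\theta$ with $\theta(e_j)\alpha\equiv\pm\delta_j \pmod 1$, where the signs are prescribed and $0<\delta_1\ll\cdots\ll\delta_m\ll1$. For $t\in S$, the point $\theta(t)\alpha$ is close to $0$, on the side given by the sign of index $j(t)$. So $(x_+,x_-)$ is an $\Ind_{fl}$-pair, although the system has no nontrivial pair that is independent along long finite IP-sets \cite{DDMSY}.
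\end{ex}

\subsection{Flags in distal systems}

Let $(Y,T)$ be a minimal distal $\Z^r$-system. The group $\Z^r\times\Hom(\Z^m,\Z^r)\cong\Z^{r(m+1)}$ acts on $\PP_m(Y)$ by
\begin{equation}\label{action}
((k,\theta)c)(t)=T^{k+\theta(t)}c(t).
\end{equation}
This action is distal, and $\PP_m(Y)$ is the orbit closure of any constant map. So it is minimal, by (D2).

\begin{lem}\label{distal}
Let $V_1,\ldots,V_m\subset Y$ be open sets whose closures have a common point $y$. For every $N$ there is $c\in\PP_m(Y)$ such that $c(t)\in V_{j(t)}$ for all $t\in S_{m,N}$.
\end{lem}

\begin{proof}
For $1\le j\le m+1$ consider the open set
$$O_j=\{c\in\PP_m(Y):\ c(t)\in V_{j(t)}\text{ for all }t\in S\text{ with }j(t)\ge j\}.$$
We show by descending induction that $O_j$ contains a map $c$ with $c(0)=y$. For $j=m+1$ take the constant map.

Let $\kappa_i$ be the endomorphism of $\Z^m$ that replaces the $i$-th coordinate by $0$. The space $\PP_m(Y)$ is stable under $c\mapsto c\circ\kappa_i$. If $t\in S$ and $i<j(t)$, then $\kappa_it\in S$ and $j(\kappa_it)=j(t)$. Hence $O_{j+1}$ is stable under $c\mapsto c\circ\kappa_i$ for every $i\le j$.

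Let $1\le j\le m$, and suppose that $c\in O_{j+1}$ and $c(0)=y$. The map
$$\sigma:\PP_m(Y)\to Y\times Y,\qquad \sigma(c')=(c'(0),c'(e_j)),$$
is onto, since its image is closed and contains all the pairs $(T^ay,T^by)$. It is a factor map between minimal distal systems for the action \eqref{action}, so it is open.

Now $c\circ\kappa_j\in O_{j+1}$ and $\sigma(c\circ\kappa_j)=(y,y)$. Thus $\sigma(O_{j+1})$ is a neighborhood of $(y,y)$. As $y\in\overline{V_j}$, there is $c'\in O_{j+1}$ with $c'(0)=y$ and $c'(e_j)\in V_j$. The map $c'\circ\kappa_1\circ\cdots\circ\kappa_{j-1}$ belongs to $O_{j+1}$, equals $y$ at $0$, and equals $c'(e_j)$ on all of $F_j$. So it belongs to $O_j$.
\end{proof}

\subsection{Two criteria for independence}

We lift Lemma \ref{distal} first through a topological factor map, and then through a measurable isomorphism.

\begin{prop}\label{rp}
If $(X,T)$ is a minimal system, then $\RP^{[\infty]}\subset\Ind_{fl}(X,T)$.
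\end{prop}

\begin{proof}
Let $\pi:X\to Y=X_\infty$ be the factor map and let $\pi(x_0)=\pi(x_1)=y$. Fix $s,m,N$ and $U_j$ as in \eqref{finite}, and put $V_j={\rm int}\,\pi(U_j)$. By (D1), $y\in\overline{V_j}$ for all $j$.

By Lemma \ref{distal} and the minimality of \eqref{action}, the pairs $(k,\theta)$ such that $T^{k+\theta(t)}y\in V_{j(t)}$ for all $t\in S$ form a syndetic subset of $\Z^{m+1}$. Such a set is not contained in finitely many hyperplanes, so we can choose $\theta$ injective on $S$. Apply Theorem \ref{tcf} to the distinct integers $\theta(t)$, $t\in S$, with $n=1$. It gives $q\in\Z$ and $x\in X$ such that \eqref{finite} holds for $q\theta$.
\end{proof}

The next proof uses the continuity of certain dual functions on nilsystems. For parallelepipeds, this property was used by Host, Kra and Maass \cite{HKM10}.

\begin{prop}\label{meas}
Let $(X,T)$ be a minimal $\Z^r$-system with an invariant probability measure $\mu$. Suppose that $(X,\mu,T)$ is measurably isomorphic to $(Z,\nu,T)$, where $Z$ is a $\Z^r$-system of order $d$ and $\nu$ is its invariant measure. If $X$ has no nontrivial $\Ind_{fl}$-pair, then $X$ is a topological factor of $Z$.
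\end{prop}

\begin{proof}
Let $\iota:Z\to X$ be the isomorphism, and let $W\subset Z\times X$ be the support of the image of $\nu$ under $z\mapsto(z,\iota z)$. This measure is ergodic, so $W$ is an orbit closure, and it is minimal by (D3). Both projections of $W$ are onto. It suffices to show that $(x_0,x_1)$ is an $\Ind_{fl}$-pair whenever $(y,x_0),(y,x_1)\in W$. The closed set $W$ is then the graph of a factor map.

Fix $s,m,N$ and $U_j$ as in \eqref{finite}. Let $E_j=\iota^{-1}U_j$, and let $V_j$ be the interior of the projection of $W\cap(Z\times U_j)$ to $Z$. By (D1), $y\in\overline{V_j}$. By the definition of $W$ as a support,
\begin{equation}\label{dense}
\nu(V\cap E_j)>0\quad\text{for every nonempty open set }V\subset V_j.
\end{equation}

The system $\PP_m(Z)$ is an inverse limit of orbit closures in nilsystems. So it has a unique invariant probability measure $\lambda$, and $\lambda$ has full support. For Borel functions $\phi_t:Z\to[0,1]$, $t\in S$, we have
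\begin{equation}\label{form}
\Lambda\big((\phi_t)\big):=\int\prod_{t\in S}\phi_t(c(t))\,d\lambda(c)
=\lim_{M\to\infty}\E_{|\theta|\le M}\int\prod_{t\in S}\phi_t\circ T^{\theta(t)}\,d\nu ,
\end{equation}
where $\theta$ runs over $\Hom(\Z^m,\Z^r)\cong\Z^{rm}$. For continuous functions this follows from unique ergodicity. It extends to Borel functions by $L^1$-approximation, because all the one-coordinate marginals on both sides equal $\nu$.

\medskip
\noindent{\bf Claim.} \emph{Fix $t_0\in S$ and the functions $\phi_t$, $t\ne t_0$. There is a continuous function $D\ge0$ on $Z$ such that $\Lambda((\phi_t))=\int\phi_{t_0}D\,d\nu$ for all $\phi_{t_0}$.}
\medskip

Such a $D$ exists in $L^\infty(\nu)$: it is the conditional expectation of $\prod_{t\ne t_0}\phi_t(c(t))$ given $c(t_0)$. Let $(\lambda_z)$ be a relatively invariant measure for the factor map $c\mapsto c(t_0)$. By unique ergodicity, $\lambda=\int\lambda_z\,d\nu(z)$. If the $\phi_t$ are continuous, then $D(z)=\int\prod_{t\ne t_0}\phi_t(c(t))\,d\lambda_z(c)$ is continuous.

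Now let $t\ne t_0$, and let $q$ be the greatest common divisor of the coordinates of $t-t_0$. The homomorphism $\theta\mapsto\theta(t-t_0)$ has image $q\Z^r$. Let $\mathcal I$ be the $\sigma$-algebra of $q\Z^r$-invariant sets. By \eqref{form} and the mean ergodic theorem, for $\phi,\phi':Z\to[0,1]$,
$$\int\phi(c(t_0))\,\phi'(c(t))\,d\lambda=\int\phi\cdot\E(\phi'|\mathcal I)\,d\nu\le q^r\int\phi\,d\nu\int\phi'\,d\nu .$$
The inequality holds because, by ergodicity, the $q^r$ translates of $\E(\phi'|\mathcal I)$ add up to the constant $q^r\int\phi'\,d\nu$. Therefore, changing $\phi_t$ by $\eta$ in $L^1(\nu)$ changes $D$ by at most $q^r\eta$ in $L^\infty(\nu)$. So in general $D$ is a limit in $L^\infty(\nu)$ of nonnegative continuous functions. As $\nu$ has full support, the claim follows.

\medskip
By Lemma \ref{distal}, $\Lambda>0$ when $\phi_t=1_{V_{j(t)}}$ for all $t$. We replace these functions by $1_{E_{j(t)}}$, one index at a time. At each step the claim gives a continuous $D\ge0$ with $\int_{V_{j(t)}}D\,d\nu>0$. Then $D>0$ on a nonempty open subset of $V_{j(t)}$, and \eqref{dense} gives $\int_{E_{j(t)}}D\,d\nu>0$. So $\Lambda$ remains positive.

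At the end, \eqref{form} provides $\theta$ with $\nu\big(\bigcap_{t\in S}T^{-\theta(t)}E_{j(t)}\big)>0$. For almost every $z$ in this set, $x=\iota z$ satisfies \eqref{finite}.
\end{proof}

\section{The structure of multiple correlation sequences}\label{s-corr}

\subsection{Correlations do not separate independent pairs}

Let $\DD$ be the closed unit disc in $\C$.

\begin{lem}\label{compact}
Let $A$ and $A'$ be countable abelian groups.
\begin{enumerate}
\item If $a\in\cC_{\ell,k}(A)$, $n_0\in A$ and $\theta\in\Hom(A',A)$, then $t\mapsto a(n_0+\theta(t))$ belongs to $\cC_{\ell,k}(A')$. The same holds for $\cL_\ell$.
\item The correlations on $A$ form an algebra closed under complex conjugation. The scalar multiples of elements of $\cL_\ell(A)$ form a vector space.
\item $\cC_{\ell,k}(A)$ and $\cL_\ell(A)$ are closed subsets of $\DD^A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Composition with an affine map preserves polynomial maps. For $\cL_\ell$, absorb $g_i(n_0)$ into $f_i$.

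(2) Let $G\times G'$ act on the product of the two spaces to obtain products. To obtain sums, let it act on their disjoint union, after adding constant functions so that the two values of $\ell$ agree.

(3) Let $a_j\to a$ pointwise, where $a_j$ is given by $G^{(j)},\mu_j,g_i^{(j)},f_i^{(j)}$. The maps $g_i=(g_i^{(j)})_j$ are polynomial for the product filtration on $\prod_jG^{(j)}$, which has length $k$. Let $G$ be the countable subgroup generated by their values, with the induced filtration. It acts on the $j$-th space through its $j$-th coordinate.

Let $G$ act on $\Omega=(\DD^{\ell+1})^G$ by $(h\xi)(g)=\xi(gh)$. The map $\omega\mapsto\big(f_i^{(j)}(g\omega)\big)_{i,g}$ is equivariant, so it sends $\mu_j$ to an invariant measure $\nu_j$ on $\Omega$. With the continuous functions $f_i(\xi)=\xi(1)_i$, we have
$$a_j(n)=\int\prod_{i=0}^\ell f_i\circ g_i(n)\,d\nu_j .$$
Any weak$^*$ limit point of $(\nu_j)$ is invariant and represents $a$. If all the $a_j$ are given by data as in the definition of $\cL_\ell(A)$, then so is $a$.
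\end{proof}

\begin{lem}\label{noosc}
Let $(X,T)$ be a minimal $\Z^r$-system, $x\in X$ and $f\in C(X)$. Suppose that $n\mapsto f(T^nx)$ is a uniform limit of correlations. Then, for every $c\in\PP(X)$, the averages of $f\circ c$ converge along every F{\o}lner sequence of $\HH$. Any $f$ with this last property satisfies $f(x_0)=f(x_1)$ for all $(x_0,x_1)\in\Ind_{fl}(X,T)$.
\end{lem}

\begin{proof}
Since the orbit of $x$ is dense, $c(t)=\lim_iT^{k_i+\theta_i(t)}x$ for some $k_i$ and $\theta_i$. Let $a$ be a correlation with $|f(T^nx)-a(n)|\le\eta$ for all $n$. By Lemma \ref{compact}, a subsequence of the functions $t\mapsto a(k_i+\theta_i(t))$ converges pointwise to a correlation on $\HH$, and this correlation is within $\eta$ of $f\circ c$. As $\eta$ is arbitrary, Theorem \ref{walsh} gives the first assertion.

The sets
$$\Phi_j=e_j+\{0,\ldots,j\}^{j-1}\subset F_j$$
form a F{\o}lner sequence of $\HH$, since $|\Phi_j\triangle(\Phi_j+e_i)|=2|\Phi_j|/(j+1)$ for $i<j$. If $(x_0,x_1)$ is an $\Ind_{fl}$-pair, choose $c$ equal to $x_0$ on $F_j$ for even $j$ and to $x_1$ for odd $j$. The averages of $f\circ c$ over $\Phi_j$ alternate between $f(x_0)$ and $f(x_1)$, so these numbers are equal.
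\end{proof}

\subsection{A bound for the order}

For a bounded sequence $w$ on $\Z^r$, put $\Delta_hw(n)=w(n+h)\overline{w(n)}$ and
$$[w]_0=\limsup_{N\to\infty}\big|\E_{|n|\le N}w(n)\big|,\qquad [w]_{j+1}=\limsup_{H\to\infty}\E_{|h|\le H}[\Delta_hw]_j .$$
The next lemma is the anti-uniformity property of \cite{F15,FH}, for nilpotent groups. The proof is Bergelson's PET induction \cite{Be}, in the nilpotent form of \cite{L98,ZK14}.

\begin{lem}\label{pet}
There is $d=d(\ell,k)\geq1$ such that $[aw]_0=0$ whenever $a\in\cC_{\ell,k}(\Z^r)$ and $[w]_d=0$. For $a\in\cL_\ell(\Z^r)$ one can take $d=\ell$.
\end{lem}

\begin{proof}
Fix the action of $G$. Call a \emph{family} a finite set $\cS$ of polynomial maps that take the value $1$ at $0$, with $1\in\cS$. Let $\Theta(\cS,w)$ be the supremum of $[aw]_0$ over the sequences
$$a(n)=\int\prod_{g\in\cS}f_g\circ g(n)\,d\mu,\qquad |f_g|\le1 .$$
Every $a\in\cC_{\ell,k}$ has this form with $|\cS|\le\ell+1$. To see this, absorb $g_i(0)$ into $f_i$, so that $g_i$ becomes $g_i(0)^{-1}g_i$. Then multiply all the maps on the right by the inverse of the first one, which is a change of variable in the integral, and merge equal maps.

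The \emph{level} of $g\ne1$ is the largest $l$ with $g\in P_l$. If $\cS\neq\{1\}$, choose $g_*\in\cS\setminus\{1\}$ of maximal level $l_*$. Put $g^h(n)=g(h)^{-1}g(n+h)$ and
$$\cS_h=\{gg_*^{-1},\ g^hg_*^{-1}:\ g\in\cS\setminus\{1\}\}.$$
This is a family. If $\cS=\{1\}$, put $\cS_h=\{1\}$.

Let $v_n=w(n)\prod_{g\ne1}f_g\circ g(n)\in L^2(\mu)$. The Cauchy--Schwarz and van der Corput inequalities give
$$[aw]_0^2\le2^r\limsup_{H\to\infty}\E_{|h|\le H}\limsup_{N\to\infty}\big|\E_{|n|\le N}\langle v_{n+h},v_n\rangle\big| .$$
Write $f_g\circ g(n+h)=(f_g\circ g(h))\circ g^h(n)$ and change variable by $g_*(n)^{-1}$. We get
\begin{equation}\label{vdc}
\Theta(\cS,w)^2\le2^r\limsup_{H\to\infty}\E_{|h|\le H}\,\Theta(\cS_h,\Delta_hw).
\end{equation}

The \emph{weight} of $\cS$ is the vector $(m_0,\ldots,m_k)$, where $m_l$ is the number of cosets $P_{l+1}g$ with $g\in\cS$ of level $l$. If $g\in\cS$ has level $l$, then $D_hg\in P_{l+1}$, and the constant $g(h)=D_hg(0)$ lies in $G_{l+1}$. Hence
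$$g^h=g(h)^{-1}\cdot D_hg\cdot g\in P_{l+1}g,$$
so adding the maps $g^h$ does not change the weight. Right multiplication by $g_*^{-1}$ preserves $m_l$ for $l<l_*$. It decreases $m_{l_*}$ by one, because exactly the coset of $g_*$ is sent to $P_{l_*+1}$. So $\cS_h$ has lexicographically smaller weight than $\cS$, unless $\cS=\{1\}$.

Moreover $|\cS_h|\le2|\cS|$, so a bound on $|\cS|$ leaves finitely many possible weights for $\cS_h$. By well-founded induction on the weight, the number of steps needed to reach $\{1\}$ is bounded in terms of the weight and the size of $\cS$. It is therefore at most some $d=d(\ell,k)$. If $\cS$ consists of homomorphisms into an abelian group, then $g^h=g$, each step reduces the size, and $\ell$ steps suffice.

Since $\Theta(\{1\},w)=[w]_0$, iterating \eqref{vdc} and using Jensen's inequality gives $\Theta(\cS,w)^{2^d}\le C_{r,d}\,[w]_d$.
\end{proof}

\subsection{The decomposition}

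The following statement contains Theorem \ref{A}, and it also identifies the nilsequence.

\begin{thm}\label{main}
Let $a\in\cC_{\ell,k}(\Z^r)$, let $d$ be given by Lemma \ref{pet}, and let $u$ be a minimal idempotent of $\beta\Z^r$. Then $\psi=ua$ is a $d$-step nilsequence, it belongs to $\cC_{\ell,k}(\Z^r)$, and $a-\psi$ is null. No other nilsequence differs from $a$ by a null sequence. If $a\in\cL_\ell(\Z^r)$, one can take $d=\ell$.
\end{thm}

\begin{proof}
Let $X\subset\DD^{\Z^r}$ be the orbit closure of $\psi$ under the shift, and let $f(x)=x(0)$, so that $f(T^nx)=x(n)$. By (D3), $X$ is minimal. By Lemma \ref{compact}, $X\subset\cC_{\ell,k}$, and $X\subset\cL_\ell$ if $a\in\cL_\ell$.

\medskip
\noindent\emph{Step 1: $X$ has no nontrivial $\Ind_{fl}$-pair.} By Lemma \ref{noosc}, every such pair satisfies $x_0(0)=x_1(0)$. Since $\Ind_{fl}(X,T)$ is invariant, $x_0=x_1$.

\medskip
\noindent\emph{Step 2: $X$ has order $d$ in the measurable sense.} Let $\mu$ be an ergodic measure on $X$, and put $\phi=f-\E(f|Z_d)$. Then $\hk{\phi}_{d+1}=0$. For almost every $x$, the pointwise ergodic theorem holds for $f\bar\phi$ and for all finite products of translates of $\phi$ and $\bar\phi$. Fix such an $x$ and put $w(n)=\bar\phi(T^nx)$. Induction on $j$ and the Cauchy--Schwarz inequality give $[w]_j\le\hk{\phi}_{j+1}^{2^j}$. So $[w]_d=0$, and Lemma \ref{pet}, applied to the correlation $x$, gives
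$$\int|\phi|^2\,d\mu=\int f\bar\phi\,d\mu=\lim_{N\to\infty}\E_{|n|\le N}\,x(n)w(n)=0 .$$
Thus $f$ is measurable with respect to $Z_d$. Its translates generate the Borel $\sigma$-algebra of $X$. By Theorem \ref{hk}, $(X,\mu,T)$ is isomorphic to a $\Z^r$-system $Z$ of order $d$.

\medskip
\noindent\emph{Step 3: $\psi$ is a nilsequence.} By Steps 1 and 2 and Proposition \ref{meas}, there is a continuous factor map $\pi:Z\to X$. If $\pi(z)=\psi$, then $\psi(n)=(f\circ\pi)(T^nz)$.

\medskip
\noindent\emph{Step 4: $e=a-\psi$ is null.} We have $ue=ua-u(ua)=0$. So there are cubes, with sides tending to infinity, on which $\sup|e|$ tends to $0$. If $e$ were not null, there would also be cubes, with sides tending to infinity, on which the average of $|e|^2$ stays bounded away from $0$. Interlacing the two sequences gives a F{\o}lner sequence along which the averages of $|e|^2$ diverge. But $|e|^2$ is a correlation by Lemma \ref{compact}, and this contradicts Theorem \ref{walsh}.

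\medskip
Finally, the difference of two nilsequences is minimal, and a minimal null sequence vanishes. This proves uniqueness.
\end{proof}

\section{Topological complexity of higher order}\label{s-comp}

In this section $r=1$ and $d\geq1$.

\subsection{The complexity function}

A \emph{box} in a product $W_0\times\cdots\times W_d$ is a set $B_0\cap\cdots\cap B_d$, where membership of a point $w$ in $B_i$ does not depend on the coordinate $w_i$. These are the cylinder intersections of multiparty communication complexity \cite{CFL,BNS}. A finite intersection of boxes is a box.

\begin{de}
Let $\U$ be a finite open cover of a system $(X,T)$. Its \emph{complexity of order $d$}, denoted by $c_d(\U,n)$, is the least number of boxes that cover $X\times\{0,\ldots,n\}^d$ and are each sent into a single member of $\U$ by the map
$$(x,n_1,\ldots,n_d)\mapsto T^{n_1+\cdots+n_d}x .$$
\end{de}

Let $c(\U,n)$ be the usual complexity, the least size of a subcover of $\bigvee_{i=0}^nT^{-i}\U$. For $d=1$ the boxes are the rectangles $V\times F$, and
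$$c_1(\U,n)\le|\U|\,c(\U,n),\qquad c(\U,n)\le2^{c_1(\U,n)} .$$
For the first inequality, use the rectangles $V\times\{i:U_i=U\}$, where $V=\bigcap_iT^{-i}U_i$ runs over a subcover and $U\in\U$. For the second, note that each atom of the algebra generated by the first factors of the rectangles lies in a member of $\bigvee_{i=0}^nT^{-i}\U$.

\begin{lem}\label{bounded}
If $(X,T)$ has order $d$, then $c_d(\U,\cdot)$ is bounded for every $\U$.
\end{lem}

\begin{proof}
Fix $x_*\in X$. By minimality, for all $x\in X$ and ${\bf n}\in\Z^d$,
$$\big((T^{{\bf n}\cdot\ep}x_*)_{\ep\in\{0,1\}^d},\ (T^{{\bf n}\cdot\ep}x)_{\ep\in\{0,1\}^d}\big)\in\Q^{[d+1]}.$$
The last coordinate of this point is $T^{n_1+\cdots+n_d}x$. Each of the other coordinates is independent of at least one of the variables $x,n_1,\ldots,n_d$. By Theorem \ref{top} and compactness, the last coordinate of a point of $\Q^{[d+1]}$ is a uniformly continuous function of the others.

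Partition $X$ into $K$ sets of small diameter. Prescribing the cell of each of the other coordinates defines a box. On this box the last coordinate varies by less than a Lebesgue number of $\U$. Hence $c_d(\U,n)\le K^{2^{d+1}-1}$.
\end{proof}

For $w\in\Z^{d+1}$ write $\Sigma w=w_0+\cdots+w_d$. Let ${\bf e}_0,\ldots,{\bf e}_d$ be the standard basis, and let $\Pi=\{w:\Sigma w=0\}$. We say that a sequence $a$ is \emph{$(d,\eta)$-simple} if $\Z^{d+1}$ is covered by finitely many boxes, on each of which $a(\Sigma w)$ has oscillation at most $\eta$.

\begin{lem}\label{simple}
Suppose that $c_d(\U,\cdot)$ is bounded and that $f$ has oscillation at most $\eta$ on each member of $\U$. Then $n\mapsto f(T^nx)$ is $(d,\eta)$-simple for every $x\in X$.
\end{lem}

\begin{proof}
Let $C=\sup_nc_d(\U,n)$. Pull back an optimal cover of $X\times\{0,\ldots,2n\}^d$ by the map $w\mapsto(T^{w_0-dn}x,w_1+n,\ldots,w_d+n)$. This gives $C$ boxes of $\Z^{d+1}$, some possibly empty, that cover $[-n,n]^{d+1}$ and on which $f(T^{\Sigma w}x)$ has oscillation at most $\eta$. Pass to a subsequence along which the indicators of the $C(d+1)$ sets defining the boxes converge pointwise. The limit boxes have the required property.
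\end{proof}

\begin{lem}\label{avg}
A $(d,\eta)$-simple sequence is uniformly within $\eta$ of a scalar multiple of an element of $\cL_d(\Z)$.
\end{lem}

\begin{proof}
Let $B^1,\ldots,B^C$ be the boxes, all nonempty, and let $\alpha_k$ be a value of $a(\Sigma w)$ on $B^k$. The function
$$b=\sum_k\alpha_k1_{B^k}\prod_{l<k}(1-1_{B^l})$$
satisfies $|a(\Sigma w)-b(w)|\le\eta$, and it is a finite linear combination of indicators of boxes. If $B=B_0\cap\cdots\cap B_d$ is one of these boxes and $v\in\Pi$, then
$$1_B(v+n{\bf e}_0)=\prod_{i=0}^d1_{B_i}\big(v+n({\bf e}_0-{\bf e}_i)\big),$$
and all the arguments on the right lie in $\Pi$.

The finitely many functions $1_{B_i}|_\Pi$ define a point of a full shift over $\Pi$. Choose a F{\o}lner sequence of $\Pi$ along which the empirical measures of this point converge. Along it, the averages of $v\mapsto1_B(v+n{\bf e}_0)$ converge to an element of $\cL_d(\Z)$, the $i$-th transformation being the shift by ${\bf e}_0-{\bf e}_i$. Now average the inequality $|a(n)-b(v+n{\bf e}_0)|\le\eta$ over $v$, and use Lemma \ref{compact}(2).
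\end{proof}

\subsection{Bochner's criterion of order $d$}

For $d=1$, condition (2) below says that the translates of $a$ form a relatively compact subset of $\ell^\infty$. The approximation of nilsequences by correlations was first proved in \cite{F15}. The colouring argument in the proof goes back to Chandra, Furst and Lipton \cite{CFL}.

\begin{thm}\label{bochner}
For a bounded sequence $a:\Z\to\C$, the following are equivalent.
\begin{enumerate}
\item $a$ is a $d$-step nilsequence.
\item $a$ is $(d,\eta)$-simple for every $\eta>0$.
\item $a$ is minimal, and is a uniform limit of sequences $\int f_0\cdot\prod_{i=1}^df_i\circ T_i^n\,d\mu$ with commuting $T_i$ and bounded $f_i$.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$ follows from Lemmas \ref{bounded} and \ref{simple}.

$(2)\Rightarrow(3)$. By Lemma \ref{avg} only minimality needs proof. Fix $L$ and $\eta$. Intersecting translates of the boxes, we cover $\Z^{d+1}$ by finitely many boxes on which all the functions $a(\Sigma w+l)$, $|l|\le L$, have oscillation at most $\eta$.

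By the multidimensional IP van der Waerden theorem \cite{FW}, every IP-set in $\Z$ contains some $q$ for which there is $v\in\Pi$ with all the points $v+q({\bf e}_i-{\bf e}_0)$, $0\le i\le d$, in a single box $B=\bigcap_iB_i$. The point $v-q{\bf e}_0$ differs from the $i$-th of these points only in the $i$-th coordinate, so it lies in every $B_i$. Thus $v$ and $v-q{\bf e}_0$ both belong to $B$, and
$$|a(l-q)-a(l)|\le\eta\qquad\text{for }|l|\le L.$$
The set of $q$ satisfying these inequalities meets every IP-set, so it is syndetic. Hence $a$ is minimal.

$(3)\Rightarrow(1)$. Choose a minimal idempotent $u$ with $ua=a$. If $a'$ is a multiple of an element of $\cL_d(\Z)$ and $\|a-a'\|_\infty\le\eta$, then $\|a-ua'\|_\infty\le\eta$. By Theorem \ref{main}, $ua'$ is a $d$-step nilsequence.
\end{proof}

\subsection{Characterizations of nilsystems}

\begin{proof}[Proof of Theorem \ref{B}]
One implication is Lemma \ref{bounded}. Conversely, let $x$ be a transitive point and let $(f_i)$ be a dense sequence in $C(X)$. By Lemma \ref{simple} and Theorem \ref{bochner}, each $f_i(T^nx)$ is a $d$-step nilsequence. So $f_i(T^nx)=f_i'(T^nz)$ for a system $Z$ of order $d$, a point $z\in Z$ and functions $f_i'\in C(Z)$.

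Every $(z',x')$ in the orbit closure of $(z,x)$ satisfies $f_i(x')=f_i'(z')$ for all $i$. This orbit closure is therefore the graph of a factor map $Z\to X$. By Theorem \ref{top}, $X$ has order $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
$(1)\Rightarrow(2)$. As $X$ is the inverse limit of the $X_d$, every open cover is refined by the preimage of an open cover of some $X_d$. Apply Lemma \ref{bounded} to $X_d$ and pull back the boxes.

$(2)\Rightarrow(3)$ follows from Lemmas \ref{simple} and \ref{avg}. Lemma \ref{noosc} gives $(3)\Rightarrow(4)\Rightarrow(5)$, and Proposition \ref{rp} gives $(5)\Rightarrow(1)$.

Finally, let $X$ be any minimal system. The image in $X_\infty$ of an $\Ind_{fl}$-pair is an $\Ind_{fl}$-pair, and it is trivial by $(1)\Rightarrow(5)$. So $\Ind_{fl}(X,T)\subset\RP^{[\infty]}$. The reverse inclusion is Proposition \ref{rp}.
\end{proof}

\section{Applications and questions}\label{s-app}

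\subsection{Return times}

A \emph{Nil$_d$ Bohr$_0$-set} is a set containing $\{n:T^nx\in U\}$, where $U$ is a neighborhood of a point $x$ in a $d$-step nilsystem. Huang, Shao and Ye \cite{HSY} deduced from \cite{BHK} that the common differences of the arithmetic progressions of a given length in a set of positive density contain such a set, up to density zero. By an example of Alweiss \cite{Al}, the exceptional set cannot be omitted. Theorem \ref{A} extends their result to the multidimensional polynomial Szemer\'edi theorem. We write $d^*$ for upper Banach density.

\begin{cor}
Let $E\subset\Z^q$ satisfy $d^*(E)>0$, and let $p_1,\ldots,p_\ell:\Z\to\Z^q$ be polynomials that vanish at $0$. There are $\delta>0$ and a Nil$_d$ Bohr$_0$-set $B$, with $d$ as in Theorem \ref{A}, such that
$$d^*\big(E\cap(E-p_1(n))\cap\cdots\cap(E-p_\ell(n))\big)>\delta$$
for all $n\in B$ outside a set of Banach density zero. If the $p_i$ are linear, one can take $d=\ell$.
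\end{cor}

\begin{proof}
By Furstenberg's correspondence principle, the left side is at least $a(n)=\mu\big(A\cap\bigcap_iT^{-p_i(n)}A\big)$, for some measure preserving $\Z^q$-action and some set $A$ with $\mu(A)>0$. Let $\psi=ua$, so that $\psi(0)=u\text{-}\!\lim_na(n)$.

Suppose that $\psi(0)=0$. Since $u$ is idempotent, there is a sequence $(n_i)$ such that, for each $j$, all finite sums of distinct terms $n_i$ with $i\ge j$ lie in $\{n:a(n)<1/j\}$. Then $a$ has IP-limit zero along this IP-system. But Bergelson and McCutcheon \cite{BM} proved that every IP-system has a subsystem along which the IP-limit of $a$ is positive. So $\psi(0)=4\delta>0$.

Choose a sequence $\psi'(n)=f(T^nx)$ on a $d$-step nilsystem with $\|\psi-\psi'\|_\infty\le\delta$, and put $B=\{n:|\psi'(n)-\psi'(0)|<\delta/2\}$. Then $\psi>3\delta/2$ on $B$, while $|a-\psi|\le\delta/2$ outside a set of Banach density zero.
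\end{proof}

\subsection{Primes}

\begin{cor}
In Theorem \ref{A}, suppose that $r=1$ and that the transformations commute. Then the null part $e$ is also null along the primes $p_1<p_2<\cdots$, that is, $\frac1N\sum_{n\le N}|e(p_n)|\to0$.
\end{cor}

\begin{proof}
Let $\Lambda'(n)=\log n$ if $n$ is prime and $\Lambda'(n)=0$ otherwise. Let $W$ be the product of the primes below $w$, and let $\varphi$ be Euler's function. By \cite[Proposition 3.6]{FHK}, every sequence $b$ of the form \eqref{corr} with commuting transformations satisfies
$$\lim_{w\to\infty}\limsup_{N\to\infty}\ \max_{\substack{1\le j\le W\\ (j,W)=1}}\Big|\frac1N\sum_{n\le N}\Big(\frac{\varphi(W)}{W}\Lambda'(Wn+j)-1\Big)b(Wn+j)\Big|=0 .$$
By Theorem \ref{bochner}, there is a multiple $a'$ of an element of $\cL_d(\Z)$ within $\eta$ of the nilsequence $a-e$. The sequence $b=|a-a'|^2$ is a linear combination of sequences to which the display applies. Since $b\le(|e|+\eta)^2$, its upper mean on every arithmetic progression is at most $\eta^2$. By the display and the prime number theorem, so is its upper mean along the primes. It remains to note that $|e|\le\sqrt b+\eta$ and to let $\eta\to0$.
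\end{proof}

\subsection{Questions}

Theorem \ref{A} does not describe the null part of a correlation, so it does not give a full analogue of Herglotz's theorem. Likewise, Theorems \ref{B} and \ref{C} do not describe the systems whose ordinary complexity is polynomial, a problem raised in \cite{DDMSY}. We end with two questions closer to our method.

\begin{ques}
Let $A$ be a countable abelian group. Is every correlation on $A$ the sum of a null function and a function $n\mapsto f(T^nx)$, where $f$ is continuous on a minimal $A$-system with trivial $\RP^{[d]}$ for some $d$?
\end{ques}

\begin{ques}
If a minimal system is not of order $d$, then $c_d(\U,n)\to\infty$ for some $\U$. How slow can this growth be for an infinite minimal subshift?
\end{ques}

\end{document}
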